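\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amsmath,amssymb,enumitem}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\setenumerate[1]{label=(\roman*),font=\normalfont}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\title{Velocity of the $N$-branching Brownian motion to all orders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
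\maketitle

\begin{abstract}
\noindent In the $N$-branching Brownian motion, particles diffuse and split on the real line and only the $N$ highest are kept. Write its velocity as $v_N=\sqrt2-\pi^2/(\sqrt2L_N^2)$. Brunet, Derrida, Mueller and Munier conjectured that $L_N-\log N\sim3\log\log N$. We prove the complete asymptotic expansion
\[
L_N\sim\log N+3\log L_N+c_0+\frac{c_1}{L_N}+\frac{c_2}{L_N^2}+\cdots
\]
and we compute $c_0$ and $c_1$. Thus the conjecture holds, and the single term $3\log L_N$ accounts for every iterated logarithm in $v_N$, at every order. The proof rests on a hierarchy of identities for the trajectory of the lowest particle, obtained from approximate solutions of the F-KPP equation.
\end{abstract}

\section{Introduction}

In a branching Brownian motion (BBM), particles follow independent standard Brownian motions on $\R$ and each of them splits in two at rate $1$. If position is read as fitness, selection can be modelled by discarding low particles. We study the rule that keeps the population constant: there are $N$ particles, and the lowest one is killed at each branching event. This is the $N$-branching Brownian motion, or $N$-BBM. It is a basic model for the effect of microscopic noise on an F-KPP front.

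\subsection{Statement of the results}

The $N$-BBM seen from its lowest particle has a unique stationary law. Moreover, the position of the lowest particle at time $t$, divided by $t$, converges almost surely to a constant $v_N<\sqrt2$ that does not depend on the initial configuration \cite[Theorem 1.1 and Proposition 2.1]{BT}. We define $L_N>0$ by
\[
v_N=\sqrt2-\frac{\pi^2}{\sqrt2\,L_N^2}.
\]
Two special functions enter the result. The first is the critical F-KPP wave $\omega$, the solution of $\omega''+2\omega'+\omega(1-\omega)=0$ that decreases from $1$ to $0$. It is unique up to translation and equivalent to a multiple of $z\e^{-z}$ at $+\infty$ \cite{Bramson}. We fix the translation, and define the number $\alpha$, by
\begin{equation}\label{alpha}
\omega(z)=(z+\alpha+o(1))\,\e^{-z},\qquad z\to+\infty.
\end{equation}
The second is
\[
\theta(s):=\sum_{j\ge1}(-1)^{j-1}j^2\e^{-(j^2-1)\pi^2s},\qquad s>0,
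\]
which increases from $0$ to $1$. We set $\Theta_j:=\int_0^\infty(1-\theta(s))^j\dd s$.

\begin{thm}\label{main}
There are real numbers $c_0,c_1,c_2,\dots$ such that, for every $k\ge1$, as $N\to\infty$,
\[
L_N=\log N+3\log L_N+\sum_{j=0}^{k-1}\frac{c_j}{L_N^j}+O\Big(\frac1{L_N^k}\Big).
\]
With $\gamma$ denoting Euler's constant, the first two are
\[
c_0=\alpha+\gamma-\log(2\pi^2),\qquad
c_1=\frac{3\pi^2}8-\frac32-2\pi^2\sum_{j\ge2}\frac{\Theta_j}{j(j-1)^2}.
\]
\end{thm}

Substituting this relation into itself repeatedly gives an explicit form.

\begin{cor}\label{cor}
Let $x_N:=3\log\log N+c_0$. There are polynomials $P_j$ of degree $j$ such that, for every $k\ge1$,
\[
v_N=\sqrt2-\frac{\pi^2}{\sqrt2\log^2N}\sum_{j=0}^{k-1}\frac{P_j(x_N)}{\log^jN}
+O\Big(\frac{(\log\log N)^k}{\log^{k+2}N}\Big).
\]
The first ones are $P_0=1$, $P_1(x)=-2x$ and $P_2(x)=3x^2-6x-2c_1$.
\end{cor}

\subsection{Motivations}

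Brunet and Derrida \cite{BD97} predicted, from an F-KPP equation with a cut-off, that a front carried by $N$ particles is slowed down by an amount of order $1/\log^2N$. In our notation the prediction is $L_N\sim\log N$. B\'erard and Gou\'er\'e \cite{BG} proved it for branching random walks with selection; see Mercer \cite{Mercer} for the $N$-BBM and rank-based variants. Mueller, Mytnik and Quastel \cite{MMQ} proved it for the F-KPP equation with noise, with an error $O(\log\log N/\log^3N)$ on the velocity.

Brunet, Derrida, Mueller and Munier \cite{BDMM} then argued that rare particles running far ahead of the others increase the velocity. They conjectured that
\begin{equation}\label{conj}
v_N=\sqrt2-\frac{\pi^2}{\sqrt2\log^2N}\Big(1-(6+o(1))\frac{\log\log N}{\log N}\Big).
\end{equation}
The length $\log N+3\log\log N$ appears in the work of Berestycki, Berestycki and Schweinsberg \cite{BBS} on BBM with absorption. The result closest to ours is due to Maillard \cite{Maillard}. He showed that, from a suitable initial condition and on the time scale $\log^3N$, the $N$-BBM recentred according to this length converges to a L\'evy process. The mean of that process suggests a value for $c_0$, but, as he points out, his theorem leaves open the behavior on longer time scales, and hence the velocity. Corollary \ref{cor} contains \eqref{conj}. To our knowledge, neither the coefficient $c_1$ nor the form of the full expansion had been predicted.

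Our starting point was the paper of Pain \cite{Pain} on the $L$-BBM, in which particles die at distance $L$ from the leader. He obtained the velocity $\sqrt2-\pi^2/(2\sqrt2L^2)+o(L^{-2})$ and suggested that the next order should come from a precise understanding of the fluctuations. We carry out this program, at all orders, for the $N$-BBM. Note that $L_N/\sqrt2$ is the width for which Pain's formula returns $v_N$. Our proof does not cover the $L$-BBM, whose killing barrier follows a single particle and lacks the smoothness used below.

\subsection{Proof overview and organization of the paper}

Let $b(s)$ be the position of the lowest particle, in a suitable moving frame and on the time scale $\log^2N$. The proof has three steps.

First, $b$ follows a smooth random curve, up to an error smaller than any power of $1/\log N$. We prove this by comparison with an approximate solution of the free boundary problem that describes the hydrodynamic limit \cite{DFPS,BBP}.

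Second, let $u$ solve the backward F-KPP equation. The product of $1-u$ over all particles, the killed ones being frozen at their death, is a martingale, as in McKean \cite{McKean} and Neveu \cite{Neveu}. Particles die at $b(s)$ at a constant rate, so this martingale gives an identity for the law of $b$. With a good choice of $u$, it determines the Laplace functional of $\e^{b}$, up to perturbations that carry positive powers of $1/\log N$. The identity can be seen as a nonlinear, random counterpart of the exact relations of \cite{BD15,BBD}. We build $u$ by matching an inner and an outer expansion, a method developed for the F-KPP equation in \cite{EvS,NRR,Graham}.

Third, since $b$ is smooth, the perturbations can themselves be written in terms of the Laplace functional. The identities therefore close and can be iterated, like the loop equations for random matrices \cite{BoG}. We do not need to follow the coefficients through this iteration. It suffices to approximate the velocity by some polynomial on each dyadic range of $\log N$, and to compare neighbouring ranges in the manner of Campanato \cite{Campanato}.

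Section \ref{s2} fixes the notation and gathers preliminary results. The first step is in Section \ref{s3} and the other two are in Section \ref{s4}. Section \ref{s5} computes $c_0$ and $c_1$. The letters $C$ and $c$ denote positive constants that may change from line to line. They may depend on the order of an expansion or of a derivative, but not on $N$.

\section{Some useful results}\label{s2}

\subsection{The rescaled $N$-BBM}

For large $N$, define $\ell\ge3$, $\eps$ and $\beta$ by
\[
N=\frac{\e^\ell}{\ell^3+\pi^2\ell},\qquad\eps:=\frac1\ell,\qquad\beta:=1+\pi^2\eps^2.
\]
We replace each trajectory $x(\cdot)$ by $s\mapsto\sqrt{2/\beta}\,x(\beta\ell^2s)-2\ell^2s$. From now on, the particles $X_1(s),\dots,X_N(s)$ move with generator $\ell^2(\partial_x^2-2\partial_x)$ and split at rate $\beta\ell^2$. The killing times form a Poisson process of rate $\e^\ell/\ell$, and the velocity is
\begin{equation}\label{defV}
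V:=\ell^2\big(\sqrt{2\beta}\,v_N-2\big).
\end{equation}
We treat together all $N$ in a \emph{block} $\ell_0\le\ell\le4\ell_0$, where $\ell_0$ is large, and we put
\[
D:=(\log\ell_0)^2.
\]
A quantity is \emph{negligible} if it is $O(\eps^k)$ for every $k$. For instance, $\e^{-cD}$ is negligible. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability. We set
\[
b(s):=\min_iX_i(s),\qquad U(s,x):=\frac1N\#\{i:X_i(s)>x\},\qquad W(s):=\frac1N\sum_i\e^{X_i(s)}.
\]
Then $b\le\log W$, $\e^xU\le W$, $\max_iX_i\le\ell+\log W$, and $\e^{-\pi^2s}W(s)$ is a supermartingale. The following monotone coupling is standard \cite{BG,Maillard}.

\begin{lem}\label{coupling}
Consider a BBM with the above motion and branching rate, from which particles may be removed. Suppose that initially, for every $x$, it has no more particles above $x$ than the $N$-BBM. The two processes can be coupled so that this remains true until the population of the first one exceeds $N$.
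\end{lem}
\begin{proof}
Match its particles with distinct higher particles of the $N$-BBM, and give matched particles the same increments and branching times. When selection kills a matched particle, some survivor is unmatched. This survivor is higher and takes over the match.
\end{proof}

For the stationary process and $0\le s\le1$, we have
\begin{equation}\label{logW}
\E\Big[\Big(\log\frac{W(s)}{W(0)}\Big)^2\Big]\le C\ell^4,\qquad\E\Big[\log\frac{W(s)}{W(0)}\Big]=Vs.
\end{equation}
Indeed, the supermartingale controls the upper tail. For the lower tail, apply Lemma \ref{coupling} to a single line of descent of the highest particle, and use $\max_iX_i-\ell\le\log W\le\max_iX_i$. The mean is identified by the ergodic theorem, because $\log W-b$ is stationary.

\subsection{The heat equation in a strip}

Let $\cH:=\partial_s-\partial_y^2-\pi^2$. For $h\in[1/2,1]$, set $\nu_h:=\pi^2(h^{-2}-1)$. The solution of $\cH g=0$ with $g(s,0)=0$ and $g(s,h)=f(s)$ that we shall use is
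\begin{equation}\label{poisson}
g(s,y)=\int_0^\infty\cP_h(r,y)f(s-r)\dd r,
\end{equation}
where $\cP_h(r,y)=h^{-2}\e^{-\nu_hr}\cP_1(r/h^2,y/h)$ and
\begin{equation}\label{series}
\cP_1(r,y)=2\pi\sum_{j\ge1}(-1)^{j-1}j\sin(j\pi y)\e^{-(j^2-1)\pi^2r}
=\e^{\pi^2r}\sum_{j\in\mathbb Z}\frac{2j+1-y}{\sqrt{4\pi r^3}}\e^{-(2j+1-y)^2/4r}.
\end{equation}
The kernel is nonnegative, $\int_0^1\cP_h(r,y)\dd r\le C$, and $\cP_h(r,y)\le C\e^{-\nu_hr}$ for $r\ge1$. Also $\partial_y\cP_1(r,0)=2\pi^2\theta(r)$. Below, $\partial$ stands for any partial derivative of fixed order, possibly zero.

\begin{lem}\label{kernel}
\begin{enumerate}
\item The function $\theta$ increases from $0$ to $1$, $\Theta_1=3/(4\pi^2)$, and $\cP_1(r,y)\ge2\pi\theta(r)\sin(\pi y)$.
\item If $0<y\le1/2$ and $r\ge y^2$, then $\cP_1(r,1-y)\ge cy$.
\item If $0\le f\le\e^{D^7}$ and the integral \eqref{poisson} is finite, then $|\partial g(s,y)|\le D^C(1+\partial_yg(s,0))$ for $0\le y\le D^{-8}$.
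\end{enumerate}
\end{lem}
\begin{proof}
The Laplace transform of $\cP_1(\cdot,y)$ at $z>0$ is
\[
\frac{\sinh(y\sqrt{z-\pi^2})}{\sinh\sqrt{z-\pi^2}}
=y\prod_{j\ge1}\Big(y^2+(1-y^2)\frac{j^2\pi^2}{z+(j^2-1)\pi^2}\Big).
\]
Dividing by $y$ and letting $y\to0$, we see that $\theta$ is the distribution function of $\sum_{j\ge2}E_j$, where the $E_j$ are independent exponential variables with rates $(j^2-1)\pi^2$. For $y>0$, drop the term $y^2$ in the factor $j=1$. What remains is $2\pi\sin(\pi y)$ times the transform of the distribution function of $\sum_{j\ge2}B_jE_j$, for some independent Bernoulli variables $B_j$. This proves (i).

Assertion (ii) follows from (i) when $r\ge r_0$. When $r\le r_0$ and $r_0$ is small, use the second series in \eqref{series}: the term $j=0$ is at least $cyr^{-3/2}$, and the others add up to $O(y\e^{-c/r})$.

For (iii), let $y\le D^{-8}$. The second series shows that $\theta(r)$ is of order $r^{-5/2}\e^{-1/4r}$ as $r\to0$. The two series then give $|\partial\cP_h(r,y)|\le D^C\partial_y\cP_h(r,0)$ for $r\ge D^{-8}$, and $|\partial\cP_h(r,y)|\le\e^{-cD^8}$ for $r\le D^{-8}$.
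\end{proof}

\subsection{Slowly moving fronts}

The next lemma places a front $m(s)$ at the edge of a given solution of the heat equation. It will be used twice, once at each end of the cloud of particles. Here $\eps$ is a formal variable, and compositions are understood through Taylor series at $y=0$. Let $A$ and $B$ be fixed power series in $\eps^2$ whose coefficients are polynomials in $m',m'',\dots$. We assume that the constant term of $A$ is a real number and that the constant term of $B$ is $1$.

\begin{lem}\label{formal}
Let $1/2\le h\le1-D^{-3}$ and $0<S\le D^6$. Let $g_0$ solve $\cH g_0=0$ on $(-\infty,S]\times[0,h)$, vanish at $y=0$, and be independent of $s$ for $s\le0$. Put $\lambda(s):=\partial_yg_0(s,0)$. Assume that $1\le\lambda\le\e^{D^C}$, that $\e^{\nu_hs}\lambda(s)$ is nondecreasing, and that $|\partial g_0|\le D^C\lambda$ for $y\le D^{-8}$.

Then there are formal series $g=\sum_{j\ge0}\eps^jg_j(s,y)$ and $m=\sum_{j\ge0}\eps^jm_j(s)$, with $m_0=\log\lambda$, such that
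\begin{equation}\label{bc}
g(s,\eps m)=\eps\,\e^mA,\qquad\partial_yg(s,\eps m)=\e^mB.
\end{equation}
We have $|\partial m_j|\le D^C$ for $j\ge0$. For $j\ge1$, we have $\cH g_j=0$, $g_j(s,h)=0$, and $|\partial g_j|\le D^C\lambda$ on all of $[0,h]$. The coefficients at time $s$ depend only on the restriction of $\lambda$ to $(-\infty,s]$.
\end{lem}
\begin{proof}
At $y=0$, the even $y$-derivatives of $g_0$ vanish and the odd ones are $(\partial_s-\pi^2)^i\lambda$. Suppose that $g_i$ and $m_i$ are known for $i<j$. The terms of order $\eps^j$ in \eqref{bc} read
\[
g_j(s,0)=F_j(s),\qquad\lambda m_j=\partial_yg_j(s,0)+\tilde F_j(s).
\]
Here $F_j$ and $\tilde F_j$ are linear in the $y$-derivatives at $0$ of the $g_i$, $i<j$, with coefficients that are polynomials in the $m_i$, $i<j$, and their derivatives. By induction, $|\partial F_j|+|\partial\tilde F_j|\le D^C\lambda$. We set
\[
g_j(s,y):=\int_0^\infty\cP_h(r,h-y)F_j(s-r)\dd r.
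\]
Since $\lambda(s-r)\le\e^{\nu_h\min(r,S)}\lambda(s)$, the function $g_j$ and its time derivatives are bounded by $D^C(1+S+1/\nu_h)\lambda(s)\le D^C\lambda(s)$. The equation then bounds the even $y$-derivatives, and interpolation bounds the odd ones. The second relation defines $m_j$.
\end{proof}

\section{Trajectory of the lowest particle}\label{s3}

\begin{prop}\label{smooth}
Fix $n\ge1$ and start the $N$-BBM at time $-D^6$. There is an event $\cG$, of overwhelming probability uniformly in the initial configuration, and a random smooth function $a$, such that on $\cG$, for $-D^3\le s\le s'\le0$:
\begin{enumerate}
\item $|b(s)-a(s)|\le\eps^n$, and $|a^{(j)}(s)|\le D^{C}$ for each $j\ge1$, with $C=C(n,j)$;
\item $a(s)\le a(s')+C$;
\item $a(s)$ and $\log W(s)$ are within $D^7$ of $\log W(-D^3)$;
\item $U(s,a(s)+z)=(1+o(1))(1+z)\e^{-z}$, uniformly in $s$ and in $0\le z\le\ell D^{-C}$;
\item the number of particles killed during $(s,s']$ is $(\e^\ell/\ell)(s'-s+O(\e^{-\ell/4}))$.
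\end{enumerate}
Both $\cG$ and $a-b$ are unchanged when the whole process is translated.
\end{prop}

\subsection{Proof of Proposition \ref{smooth}}

In this section we shift time, so that the process runs on $[0,S]$ with $S:=D^6$. We translate it so that $W(0)=\e^{D^2}$. By the supermartingale inequality, w.o.p.
\begin{equation}\label{Wbound}
W\le\e^{2D^2}\text{ on }[0,1],\qquad W\le\e^{11D^6}\text{ on }[0,S].
\end{equation}
Let $h:=1-D^{-3}$, so that $\nu:=\nu_h$ is of order $D^{-3}$. Let $\zeta:=\e^{-\sqrt\ell}$ and $\cH_\ell:=\partial_s-\ell^2\partial_x^2-\pi^2$. We need two lemmas, whose proofs are given in the next subsections. The first says that the level $h\ell$ is well populated. The second says that noise can be ignored below this level.

\begin{lem}\label{lower}
For each $s\in[1,S]$, w.o.p. $\e^{h\ell}U(s,h\ell+1)\ge\e^{3D^2/4}$. This is uniform in $s$ and in the initial configuration.
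\end{lem}

\begin{lem}\label{noise}
W.o.p. there are functions $Q$ and $\chi$ on $[0,S]\times[0,h\ell]$, with $Q$ Lipschitz in $s$ and smooth in $x$, and $0\le\chi(s,x)\le\1_{x<b(s)}$, such that
\begin{gather}
\e^xU(s,x+\zeta)-1\le Q(s,x)\le\e^xU(s,x)+1,\label{Qa}\\
\cH_\ell Q=-\beta\ell^2\e^x\chi+O(1)\quad\text{a.e.},\label{Qb}\\
Q(s,x)\ge\e^x-2\quad\text{if }s\ge1\text{ and }x<b(s).\label{Qc}
\end{gather}
\end{lem}

\emph{Step 1: the curve $a$.} Let $f(s):=\eps\max(Q(s,h\ell),0)$ for $s>0$ and $f(s):=\e^{D^2}$ for $s\le0$. Define $g_0$ by \eqref{poisson}. Then
\[
\lambda(s):=\partial_yg_0(s,0)=2\pi^2h^{-3}\int_{-\infty}^s\e^{-\nu(s-r)}\theta\big((s-r)/h^2\big)f(r)\dd r,
\]
so $\e^{\nu s}\lambda(s)$ is nondecreasing. By Lemma \ref{lower}, \eqref{Qa} and Fubini's theorem, w.o.p. the set $\{r\le S:f(r)<\e^{2D^2/3}\}$ has measure at most $2$. Hence $\lambda\ge\e^{D^2/2}$. By \eqref{Wbound} and Lemma \ref{kernel}(iii), we can apply Lemma \ref{formal}, which we do with $A=B=1$. Put $n':=2n+20$ and
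\[
a:=\sum_{j\le n'}\eps^jm_j=\log\lambda+o(1).
\]
The derivative bounds in (i) follow, and so does (ii), because $\nu D^3\le C$.

\emph{Step 2: an approximate solution.} By \eqref{bc}, the function $\ell\sum_{j\le n'}\eps^jg_j(s,\eps x)$ and its $x$-derivative both equal $\e^{a}$ at $x=a(s)$, up to errors that are $O(\eps^{n'}D^C\lambda)$ together with their time derivatives. We cancel these errors by adding an affine function of $x-a(s)$, multiplied by a fixed smooth cut-off in $x-a(s)$. Call the result $\bar Q(s,x)$ for $x\ge a(s)$, and set $\bar Q(s,x):=\e^x$ for $x\le a(s)$. Then $\bar Q$ is $C^1$ in $x$, and
\begin{gather}
\cH_\ell\bar Q=-\beta\ell^2\e^x\1_{x<a}+O(\eps^{n'-3}\lambda),\notag\\
\bar Q(s,a+z)=\e^a\big(1+z+O(\eps D^Cz^2)\big)\quad\text{for }0\le z\le\ell D^{-9}.\label{Qbar}
\end{gather}
In particular, $\bar Q\le\e^x$ for $x\le\ell D^{-9}$.

\emph{Step 3: comparison.} Let $s\ge1$ and $E:=Q-\bar Q$. Where $E>2$, \eqref{Qa} gives $\bar Q<\e^x$, so $x>a$ and $\cH_\ell E\le C\eps^{n'-3}\lambda$. Where $E<-2$, we must have $x\ge b$, by \eqref{Qc} and because $b\le11D^6$. So $\chi=0$ and $\cH_\ell E\ge-C\eps^{n'-3}\lambda$ there. Finally, $|E|\le2$ at $x=0$ and at $x=h\ell$.

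Therefore $F:=(|E|-3)_+$ vanishes at both ends and satisfies $\cH_\ell F\le C\eps^{n'-3}\lambda$ in the weak sense. By \eqref{Wbound}, $F(1,\cdot)\le\e^{3D^2}$. The Dirichlet semigroup of $\ell^2\partial_x^2+\pi^2$ on $(0,h\ell)$ has norm at most $C\e^{-\nu s}$ on $L^\infty$. Since $\e^{\nu s}\lambda(s)$ is nondecreasing, Duhamel's formula gives
\[
F(s,\cdot)\le C\e^{3D^2-\nu s}+CS\eps^{n'-3}\lambda(s).
\]
For $s\ge S/2$ the first term is negligible. With \eqref{Qa} and \eqref{Qbar}, we get for such $s$
\begin{equation}\label{profile}
\e^zU(s,a(s)+z)=1+z+O(\eps D^Cz^2)+O(\eps^{n'-4}),\qquad0\le z\le\ell D^{-9}.
\end{equation}
This proves (iv).

\emph{Step 4: the lowest particle.} Let $\varsigma:=\eps^{n'-5}$. By \eqref{profile}, $U(s,a+3\sqrt\varsigma)<1$, that is, $b\le a+3\sqrt\varsigma$. Also, at most $\varsigma N$ particles lie below $a(s)$.

Cut time into intervals of length $\ell\varsigma$, and put $\rho:=\ell^3\sqrt\varsigma$. Poisson, geometric and Gaussian tail bounds, applied to the BBM without selection, show that w.o.p. the following holds for all pairs of consecutive intervals. At least $\ell^3\varsigma N/2$ particles are killed in the first interval. Over the two intervals, no particle has more than $\ell^2$ descendants, and no line of descent oscillates by more than $\rho$. The function $a$ also oscillates by less than $\rho$.

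Suppose that $b(s)<a(s)-5\rho$ at some time $s$ of the second interval. Then $b<a(s)-4\rho$ throughout the first one. So each particle killed in the first interval descends from a particle that was below $a$ at the beginning of that interval. There are at most $\ell^2\varsigma N$ such descendants, a contradiction. This proves (i).

Now (iii) follows from $0\le b\le\log W\le11D^6$, and (v) is Doob's inequality for a Poisson process. \qed

\subsection{Proof of Lemma \ref{lower}}

We use moment estimates for BBM in a strip, in the spirit of \cite{BBS}. Translate the process so that $W(0)=1$, and let $x:=h\ell+1-D^2$. It is enough to show that w.o.p. $\e^xU(s,x)\ge\e^{-CD}$.

We first find $s_0\le2D\eps^2$, an integer $k$ and a level $x_0$ with
\[
\e^D\le k\le N\e^{-D},\qquad N\e^{-CD}\le k\e^{x_0}\le N,
\]
such that w.o.p. at least $k$ particles are in $[x_0,\infty)$ at time $s_0$. The particles below $-1$ contribute at most $1/\e$ to $W(0)$. Hence, for some integer $j\in[-1,\ell]$, the number $k'$ of initial particles in $[j,\infty)$ satisfies $k'\e^j\ge cN/\ell$. If $k'\ge\e^D$, take $s_0=0$, $x_0=j$ and $k=\min(k',\lfloor N\e^{-D}\rfloor)$. Otherwise $j\ge\ell-2D$, and we follow one of these particles until $s_0=2D\eps^2$. W.o.p. it has at least $k=\lceil\e^D\rceil$ descendants, which all stay above $x_0=j-CD$. None of them is killed, since w.o.p. $b\le\log W\le D$ on $[0,s_0]$.

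Now start a BBM from $k$ particles at $x_0$, and kill its particles when they leave $(z_-,z_+)$, where
\[
z_+:=x_0+\log k-D/2,\qquad z_-:=x_0+\log(k/N)+D/2.
\]
The width of this strip is $\log N-D\in[\ell-2D,\ell-2]$. The points $x_0$, $x$ and $x+1$ are inside it, at distance at least $1$ from its ends. The sum of $\e^{X}\sin(\pi(X-z_-+1)/\ell)$ over the particles $X$ is a nonnegative supermartingale, and each term is at least $\e^{z_-}/\ell$. So the probability that the population ever exceeds $N$ is at most $\ell\e^{-D/2}$.

Let $Y$ be the number of particles in $(x,x+1]$ after time $s-s_0\in[1/2,S]$. One particle at $y$ produces after time $r$ the mean density $y'\mapsto\e^{y-y'}\e^{\pi^2r}q_r(y,y')$, where $q$ is the Dirichlet heat kernel of $\ell^2\partial_x^2$ in the strip. The sine expansion of $q$ gives $\E[Y]\ge\ell^{-4}k\e^{x_0-x}$, and $\e^{\pi^2r}\int q_r(y,y')\dd y'\le C$ for all $r$. In particular, a particle at $y$ contributes at most $C\e^{y-x}$ to the mean of $Y$. The usual second moment formula, which sums over the branching point of a pair of particles, then yields
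\[
\operatorname{Var}Y\le Ck\e^{x_0-x}\big(1+\ell^2S\e^{z_+-x}\big)\le\ell^{11}\e^{-D/2}\,\E[Y]^2.
\]
Thus $Y\ge N\e^{-x-CD}$ w.o.p., and Lemma \ref{coupling} concludes. \qed

\subsection{Proof of Lemma \ref{noise}}

Let $\psi$ be smooth and nondecreasing, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Set
\[
U^\zeta(s,x):=\frac1N\sum_i\psi\Big(\frac{X_i(s)-x}\zeta\Big),\qquad\chi(s,x):=\psi\Big(\frac{b(s)-x}\zeta\Big),
\]
and define $M$ by
\[
U^\zeta(s,x)-M(s,x)=U^\zeta(0,x)+\ell^2\int_0^s\big(\partial_x^2U^\zeta+2\partial_xU^\zeta+\beta U^\zeta-\beta\chi\big)(r,x)\dd r.
\]
By It\^o's formula, for $j\le3$, $\partial_x^jM(\cdot,x)$ is a martingale whose bracket grows at rate at most $C\ell^2\zeta^{-8}U(s,x)/N$. Now $\E[U(s,x)]\le\e^{D^2+\pi^2S-x}$, and $\e^x/N\le C\ell^3\e^{-\ell/D^3}$ for $x\le h\ell$. So Doob's inequality gives
\[
\E\Big[\sup_{s\le S}|\e^x\partial_x^jM(s,x)|^2\Big]\le\e^{-\ell/(2D^3)}.
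\]
By the Sobolev inequality in $x$, w.o.p. $\e^x|\partial_x^jM|\le\zeta$ on $[0,S]\times[-1,h\ell]$ for $j\le2$. Then $Q:=\e^x(U^\zeta-M)$ satisfies \eqref{Qa} and \eqref{Qb}.

The function $U^\zeta-M$ and its image under $\eps^2\partial_s-\partial_x^2-2\partial_x$ are bounded by a constant. By the interior gradient estimate for the heat equation, $|\partial_x(U^\zeta-M)|\le C$ on $[1,S]\times[-1/2,h\ell-1]$. If $0\le x<b(s)$, then $U^\zeta(s,x-\zeta)=1$, and hence $Q(s,x)\ge\e^x(1-C\zeta)$. Since $b\le11D^6$, this gives \eqref{Qc}. \qed

\section{Existence of the expansion}\label{s4}

We fix an integer $n\ge10$, then a number $\delta>0$ that is small in terms of $n$, and set
\[
R:=\ell_0^\delta,\qquad J:=\lceil n/\delta\rceil.
\]
We write $X\prec Y$, or $X=O_\prec(Y)$, if $|X|\le R^CY$ for large $\ell_0$, with an exponent $C$ that \emph{depends only on $n$}. Constants and powers of $D$ are $\prec1$, even if they depend on $J$.

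We run the stationary $N$-BBM from time $-D^6$, take $\cG$ and $a$ from Proposition \ref{smooth}, and put
\[
p(s):=\e^{a(s)},\qquad(p,\varphi):=\int p(s)\varphi(s)\dd s.
\]
Under $\E_\xi$, the process is translated so that $\log W(-D^3)=\xi$. We integrate over this translation and write
\[
\av{F}:=\int_{-R/2}^{R/2}\E_\xi[F\1_\cG]\dd\xi.
\]

Fix a smooth probability density $\eta$ with compact support in $(0,1)$, and define the bumps $\eta_{\sigma,\tau}(s):=\tau^{-1}\eta((\sigma-s)/\tau)$. For $0\le q\le n$, let $\Phi_q$ be the set of sums $\varphi=\sum_iw_i\eta_{\sigma_i,\tau_i}$ of at most $qn$ terms, with
\[
0\le w_i\le\ell_0^{2qn},\qquad-qD^2\le\sigma_i\le0,\qquad1/R\le\tau_i\le J/R.
\]
To such a sum we attach the weight
\[
\Lambda(s):=1+\sum_{i:\,\sigma_i\ge s}w_i.
\]
These objects depend on $\ell_0$ but not on the value of $N$ within the block. This is what ``independent of $N$'' means below. All estimates are uniform in $\varphi$.

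\subsection{Proof of the expansion}

The following identities are the core of the argument. They are proved in Subsections \ref{s42} and \ref{s43}.

\begin{prop}\label{ward}
There is a function $\Pi$ of the configuration at time $0$ with the following properties. Let $q\le n$, $\varphi\in\Phi_q$ and $T=(q+1)D^2$. On $\cG$, for $|\xi|\le R/2$,
\begin{equation}\label{damp}
|\Pi|\,\e^{-(p,\varphi)}\le C\exp\Big(-R^{-5}\sup_{-T\le s\le0}\Lambda(s)p(s)\Big).
\end{equation}
There are numbers $\Delta_j\prec1$, and polynomials $\Gamma_j(s,\cdot)$ of degree at most $j$ with coefficients $\prec\Lambda(s)$, which depend on $\varphi$ but are independent of $N$, such that, with
\[
K_{\varphi,T}:=(p,\varphi)+\sum_{j=1}^n\eps^j\int_{-T}^0p(s)\Gamma_j(s,a(s))\dd s,
\]
we have
\begin{equation}\label{id1}
\av{\Pi\big(\e^{-K_{0,T}}-\e^{-K_{\varphi,T}}\big)}=\sum_{j=0}^n\eps^j\Delta_j+O_\prec(\eps^{n-3}).
\end{equation}
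For $\varphi=0$, the $\Gamma_j$ do not depend on $s$ or $q$, and, uniformly in $0<T\le1$,
\begin{equation}\label{id2}
\av{\Pi\big(\e^{-K_{0,T}}-1\big)}=VT+O_\prec(\eps^{n-3}).
\end{equation}
\end{prop}

We turn these identities into a closed system for the functional
\[
H(\varphi):=\av{\Pi\big(1-\e^{-(p,\varphi)}\big)}.
\]
Note that $H\prec1$ by \eqref{damp}.

\begin{lem}\label{closure}
Let $q<n$, $\varphi\in\Phi_q$ and $1\le d\le n$. Let $s_1,\dots,s_d\in[-(q+1)D^2,0]$ and $0\le i_1,\dots,i_d\le n$. There is a signed measure $\mu$ on $\Phi_{q+1}$, independent of $N$ and of total variation $\prec1$, such that
\[
\av{\Pi\,\e^{-(p,\varphi)}\prod_{j=1}^d\Lambda(s_j)p(s_j)a(s_j)^{i_j}}=\int H\dd\mu+O_\prec(\eps^n).
\]
\end{lem}
\begin{proof}
Consider one factor $\Lambda(s)p(s)a(s)^i$, on the event $\{\sup\Lambda p\le R^6\}$. Put $\bar p_\tau:=\int\eta(r)p(s-\tau r)\dd r$, so that $\bar p_0=p(s)$ and $\bar p_\tau=(p,\eta_{s,\tau})$. By Proposition \ref{smooth}(i), for $0\le\tau\le J/R$ we have $\bar p_\tau\sim p(s)$, and the $J$-th derivative of $\tau\mapsto\bar p_\tau\log^i\bar p_\tau$ is $\prec p(s)$. Taking a finite difference of order $J$, we get
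\begin{equation}\label{rich}
p(s)a(s)^i=\sum_{l=1}^J(-1)^{l-1}\binom Jl\,\bar p_{l/R}\log^i\bar p_{l/R}+O_\prec\big(R^{-J}p(s)\big).
\end{equation}
Next, for $|z|<1$ we have $\int_0^\infty w^{-z-2}(1-\e^{-wx})^J\dd w=C_J(z)x^{1+z}$, where $C_J$ is analytic and $C_J(0)>0$. Dividing by $C_J(z)$ and differentiating $i$ times at $z=0$, we find a polynomial $\mathsf Q_i$ such that
\begin{equation}\label{mellin}
x\log^ix=\int_0^\infty\mathsf Q_i(\log w)(1-\e^{-wx})^J\frac{\dd w}{w^2},\qquad x>0.
\end{equation}
We insert this in \eqref{rich} and restrict $w$ to $[R^{-7}\Lambda(s),\ell_0^n\Lambda(s)]$. After multiplication by $\Lambda(s)$, the discarded small values of $w$ contribute $O_\prec(R^{-J})$, because $\Lambda(s)x\le2R^6$. The discarded large values contribute $O_\prec(\ell_0^{-n})$. Both errors are $\prec\eps^n$.

Expanding $(1-\e^{-wx})^J$, we have written the factor, up to $O_\prec(\eps^n)$, as an integral of $\e^{-(p,w\eta_{s,\tau})}$ against a deterministic signed measure in $(w,\tau)$. This measure is independent of $N$, has total variation $\prec1$, and has total mass zero. We multiply these $d$ representations together and with $\e^{-(p,\varphi)}$. The resulting test functions lie in $\Phi_{q+1}$. Since the total mass is zero, each exponential $\e^{-(p,\varphi')}$ can be replaced by $\e^{-(p,\varphi')}-1$. Finally, by \eqref{damp}, the event $\{\sup\Lambda p>R^6\}$ contributes a negligible amount to both the original expression and its approximation.
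\end{proof}

We can now prove the first part of Theorem \ref{main}. Expand the exponentials in \eqref{id1} and \eqref{id2} in powers of $\eps$, keeping the factor $\e^{-(p,\varphi)}$. The remainders are $\prec\eps^n$ by \eqref{damp}. Each coefficient is an integral of quantities covered by Lemma \ref{closure}. Hence, for $q<n$ and $\varphi\in\Phi_q$,
\begin{align}
H(\varphi)&=\sum_{i=0}^n\eps^i\Delta_i+\sum_{i=1}^n\eps^i\int H\dd\mu_i^\varphi+O_\prec(\eps^{n-3}),\label{hier}\\
\ell V&=\sum_{i=1}^n\eps^{i-1}\int H\dd\mu_i+O_\prec(\eps^{n-4}).\label{hierV}
\end{align}
The signed measures $\mu_i^\varphi$ on $\Phi_{q+1}$ and $\mu_i$ on $\Phi_1$ are independent of $N$ and have total variation $\prec1$.

For a function $F$ of $N$, define the seminorm
\[
\|F\|_j:=\inf_{\deg P<j}\ \max_{N\text{ in the block}}|F-P(\eps)|,
\]
where $P$ runs over polynomials, and $P=0$ if $j\le0$. Clearly $\|\eps^iF\|_j\le\ell_0^{-i}\|F\|_{j-i}$. Let $k:=n-4$. We claim that
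\[
\|H(\varphi)\|_j\prec\ell_0^{-j}\qquad\text{for }0\le j\le k\text{ and }\varphi\in\Phi_{n-j}.
\]
For $j=0$ this is the bound $H\prec1$. For $j\ge1$ it follows by induction from \eqref{hier}: the term of index $i\ge1$ in the second sum only requires $\|H\|_{j-i}$ on $\Phi_{n-j+1}$. Then \eqref{hierV} gives $\|\ell V\|_k\prec\ell_0^{-k}$. The exponent hidden in $\prec$ does not depend on $\delta$, so for small $\delta$ we obtain
\[
\|\ell V\|_k\le\ell_0^{-k+1/2}.
\]

Take $\ell_0=2^i$, and let $P^{(i)}$ be a corresponding polynomial of degree less than $k$. On the overlap of the blocks $i$ and $i+1$, the values of $\ell_0\eps$ become dense in $[1/4,1/2]$. By Lagrange interpolation, the coefficients of degree $j$ of $P^{(i)}$ and $P^{(i+1)}$ differ by $O(\ell_0^{j-k+1/2})$. This is summable in $i$, so the coefficients converge, at this same rate, to limits $V_j$. Therefore
\begin{equation}\label{expV}
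\ell V=\sum_{j<k}V_j\eps^j+O(\eps^{k-1/2}).
\end{equation}
As $k$ is arbitrarily large, $\ell V$ has a complete asymptotic expansion in powers of $\eps$.

By \eqref{defV},
\[
\frac{\pi^2}{L_N^2}=2-\frac{2+\eps^2V}{\sqrt\beta}=\pi^2\eps^2-V_0\eps^3-\Big(V_1+\frac{3\pi^4}4\Big)\eps^4+\cdots,
\]
so $L_N-\ell$ also has such an expansion. The same is then true of
\[
L_N-\log N-3\log L_N=(L_N-\ell)-3\log(L_N/\ell)+\log\beta.
\]
Expressing $\eps$ as a series in $1/L_N$ gives the expansion in Theorem \ref{main}, with
\begin{equation}\label{cV}
c_0=\frac{V_0}{2\pi^2},\qquad c_1=\frac{V_1}{2\pi^2}+\frac32c_0^2-3c_0+\frac{3\pi^2}8.
\end{equation}

\subsection{Approximate solutions of the F-KPP equation}\label{s42}

We write $\cR u:=\partial_su+\ell^2(\partial_x^2u-2\partial_xu+\beta u(1-u))$. We need functions for which $\cR u$ is very small and whose values near the killing boundary are prescribed by $\varphi$.

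\begin{lem}\label{test}
Let $q\le n$, $\varphi\in\Phi_q$ and $T=(q+1)D^2$. There is a function $u$ of class $C^{1,2}$ on $[-T,0]\times\R$, with values in $[-1,11/10]$, that has the following properties.
\begin{enumerate}
\item For $|x|\le R$, with $\Gamma_j$ as described in Proposition \ref{ward},
\[
u(s,x)=\ell\e^{x-\ell}\Big(\varphi(s)+\sum_{j=1}^n\eps^j\Gamma_j(s,x)+O_\prec(\eps^n\Lambda(s))\Big).
\]
In this region, $u$ and its first derivatives are $\prec\ell\e^{x-\ell}\Lambda$, and $\cR u\prec\eps^{n-3}\ell\e^{x-\ell}\Lambda$.
\item For $R\le x\le\ell+R$, we have $u>0$ and $\cR u\prec\eps^{n-3}u$.
\item For $\ell/R\le x\le2\ell/R$, we have $u(s,x)\ge cR^{-1}\ell\e^{x-\ell}\big(1+\int_{s+4/R^2}^\infty\varphi\big)$.
\item For $\varphi=0$, $u$ is a function $u_*(x)$ of $x$ alone, and $|u_*(x)|\le C\ell\e^{x-\ell}$ on $[-R,\ell+R]$. For every $\varphi$, $u(0,\cdot)=u_*$.
\item There is $\Delta=\sum_{j=0}^n\eps^j\Delta_j$, with $\Delta_j$ independent of $N$ and $|\Delta_j|\le D^C$, such that $u(-T,x)-u_*(x+\Delta)$ obeys the bounds stated for $\cR u$ in (i) and (ii).
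\end{enumerate}
\end{lem}
\begin{proof}
We use the variables $t:=-s$, $y:=1-\eps x$ and $z:=\ell-x-m(t)$, where the front $m$ will be chosen below. The equation $\cR u=0$ becomes
\begin{equation}\label{inner}
\eps^2(\partial_t-m'\partial_z)u=\partial_z^2u+2\partial_zu+\beta u(1-u).
\end{equation}

\emph{Step 1: inner expansion.} Let $\cE$ be the algebra of smooth functions $w$ on $\R$, bounded with all their derivatives, such that for some polynomial $P$, the function $w-P\e^{-z}$ and all its derivatives are $O(\e^{-3z/2})$ at $+\infty$. We call $P$ the polynomial part of $w$. Since $(\e^z\omega)''=\e^z\omega^2$, we have $\omega\in\cE$, with polynomial part $z+\alpha$.

For $f\in\cE$, the equation $w''+2w'+(1-2\omega)w=f$ has a solution in $\cE$. Indeed, on a half-line $(-\infty,z_0]$ where $1-2\omega\le-1/2$, the maximum principle provides a bounded solution, which we continue to $\R$. The function $\tilde w:=\e^zw$ satisfies $\tilde w''=2\omega\tilde w+\e^zf$. By Gronwall's lemma it grows at most polynomially at $+\infty$. So $\tilde w''$ is a polynomial plus $O(\e^{-z/2})$, and we integrate twice. The equation controls the derivatives.

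We can therefore solve \eqref{inner} order by order. This gives a formal solution $\omega+\sum_{j\ge1}\eps^{2j}\omega_j$, where $\omega_j$ is a fixed polynomial in $m',m'',\dots$ with coefficients in $\cE$. Let $F^{\rm in}(t,z)$ be the series of the polynomial parts. Quadratic terms have no polynomial part, so $F^{\rm in}$ formally solves
\begin{equation}\label{linear}
\partial_z^2F=\eps^2(\partial_t-m'\partial_z+m'-\pi^2)F.
\end{equation}
We set $A:=F^{\rm in}|_{z=0}=\alpha+O(\eps^2)$ and $B:=\partial_zF^{\rm in}|_{z=0}=1+O(\eps^2)$.

\emph{Step 2: outer expansion.} For $t\le T$ and $y\in[0,1]$, let
\[
g_0(t,y):=\frac{\sin\pi y}\pi+\int_0^\infty\cP_1(r,y)\varphi(r-t)\dd r,\qquad
\lambda(t)=1+2\pi^2\int_0^\infty\theta(r)\varphi(r-t)\dd r.
\]
The boundary value of $g_0$ at $y=1$ is $\varphi(s)$. The function $\lambda=\partial_yg_0(\cdot,0)$ is nondecreasing, and $\lambda(t)\le C\Lambda(s)\le\ell^C$. By Lemma \ref{kernel}(i), $g_0\ge\lambda\sin(\pi y)/\pi$. Moreover $\partial g_0\prec\Lambda$ on $[0,1]$ for derivatives of order bounded in terms of $n$: time derivatives fall on $\varphi$, and the equation gives the others.

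By Lemma \ref{kernel}(iii), we can apply Lemma \ref{formal} with $h=1/2$ and the above $A$ and $B$. For $j\ge1$, we extend $g_j$ to $[0,1]$ by
\[
g_j(t,1-y)=-g_j(t,y),
\]
which preserves the equation. For $j\ge0$, we extend $g_j$ to $y>1$ by its Taylor polynomial of degree $n$ at $y=1$.

The formal series $F^{\rm out}:=\ell\e^{-m}g(t,\eps(m+z))$ also solves \eqref{linear}. By \eqref{bc}, it has the same value and the same $z$-derivative at $z=0$ as $F^{\rm in}$. By induction on the order, the two series coincide.

\emph{Step 3: gluing.} We now truncate $g$ and $m$ after the term $\eps^n$, and set
\[
u^{\rm in}:=\omega(z)+\sum_{j=1}^n\eps^{2j}\omega_j,\qquad u^{\rm out}:=\ell\e^{x-\ell}g(t,1-\eps x)=\e^{-z}F^{\rm out}.
\]
We take $u=u^{\rm in}$ for $z\le R$ and $u=u^{\rm out}$ for $z\ge R+1$, and interpolate in between with a fixed smooth cut-off in $z-R$. Outside $-2R\le x\le\ell+2R$ we cut $u$ off smoothly in $x$.

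For $z\le R+1$, the elements of $\cE$ that occur are $\prec\omega$. Hence $u^{\rm in}=\omega(1+O_\prec(\eps^2))$ and $\cR u^{\rm in}\prec\eps^{2n}\omega$. For $R\le z\le R+1$, Step 2 and Taylor's formula in $\eps$ show that $\e^z(u^{\rm in}-u^{\rm out})$ and its derivatives of order at most two are $\prec\eps^n$. So (ii) holds for $z\le R+1$.

For $z\ge R$ and $x\ge R$, we have $|g-g_0|\le\eps D^C\lambda\le g_0/2$. Thus $u^{\rm out}>0$, and (iii) follows from Lemma \ref{kernel}(ii). For $z\ge R$ and $x\ge0$, we have $\cR u^{\rm out}=-\beta\ell^2(u^{\rm out})^2$, and $|u^{\rm out}|\le\ell^C\e^{-R}$ is negligible. This completes (ii). For $-2R\le x\le0$, the Taylor extension adds to $\cR u$ a term $\prec\eps^{n-1}\ell\e^{x-\ell}\Lambda$. Expanding $g(t,1-\eps x)$ at $y=1$ gives the rest of (i), with
\begin{equation}\label{Gamma}
\Gamma_j(s,x)=\sum_{i=0}^j\frac{(-x)^i}{i!}\,\partial_y^ig_{j-i}(t,1).
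\end{equation}
For $t\le0$ we have $\lambda=1$, whatever $\varphi$ is. This gives (iv).

\emph{Step 4: relaxation.} Let $\lambda_\infty:=1+2\pi^2\int\varphi$. For $t\ge qD^2+D$, $g_0$ differs negligibly from $\lambda_\infty\sin(\pi y)/\pi$, derivatives included. The kernel $\cP_{1/2}$ decays like $\e^{-3\pi^2r}$. By induction on $j$, for $t\ge qD^2+(j+1)D$, the functions $g_j$ and $m_j$ therefore differ negligibly from the time-independent ones that Lemma \ref{formal} associates with $\lambda_\infty\sin(\pi y)/\pi$. This applies at $t=T$.

For a time-independent solution, $u^{\rm in}$ is a function of $z$ that does not involve $\lambda_\infty$. In addition $\partial_y^2g+\pi^2g=0$ on $[0,1]$, so \eqref{bc} gives, throughout the outer region,
\[
F^{\rm out}=B\,\frac{\sin(\pi\eps z)}{\pi\eps}+A\cos(\pi\eps z)+O_\prec(\eps^{n-1}).
\]
Here $A$ and $B$ are truncated and evaluated at $m'=m''=\dots=0$, so the main term does not involve $\lambda_\infty$ either. Thus $u(-T,\cdot)$ and $u_*$ are the same function of $z$, up to the allowed errors. This is (v), with $\Delta:=m(T)-m(0)$.
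\end{proof}

\subsection{Proof of Proposition \ref{ward}}\label{s43}

We set $\Pi(s):=\prod_i(1-u_*(X_i(s)))$ and $\Pi:=\Pi(0)$. With $u$ from Lemma \ref{test}, let
\[
M(s):=\prod_{i=1}^N\big(1-u(s,X_i(s))\big)\prod_{r}\big(1-u(r,b(r-))\big),
\]
where $r$ runs over the killing times in $(-T,s]$. Let $M_i(s)$ be the same product without the factor of $X_i(s)$. A killing only moves a factor from the first product to the second, while a branching of $X_i$ multiplies $M$ by $1-u(s,X_i)$. Hence
\begin{equation}\label{mart}
M(s)+\int_{-T}^s\sum_i\cR u(r,X_i(r))M_i(r)\dd r\quad\text{is a local martingale.}
\end{equation}

\emph{Step 1: pathwise bounds.} We work on $\cG$, with $|\xi|\le3R/4$. By Proposition \ref{smooth}(i) and (iii), $|a|\le R$ and all particles lie in $[-R,\ell+R]$. Define
\[
Z(s):=p(s)+\sum_iw_i\,p(\min(s,\sigma_i)),\qquad Y(s):=\int_{-T}^sp\varphi+\sum_{i:\,X_i(s)>R}u(s,X_i(s)).
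\]
We claim that
\begin{equation}\label{YZ}
\Lambda(r)p(r)\le CZ(s)\quad\text{for }r\le s,\qquad Y(s)\ge cR^{-3}Z(s).
\end{equation}
The first bound follows from Proposition \ref{smooth}(ii). For the second, Proposition \ref{smooth}(iv) shows that the number of particles in $(a+j,a+j+1]$ is of order $N(1+j)\e^{-j}$ for $0\le j\le3\ell/R$. Since $N\ell\e^{-\ell}\sim\eps^2$, Lemma \ref{test}(iii) gives
\[
\sum_{X_i>R}u(s,X_i)\ge cR^{-3}p(s)\Big(1+\int_{s+4/R^2}^\infty\varphi\Big).
\]
Each bump has at least a third of its mass after $s+4/R^2$, or at least a third before $s$. In the first case $s\le\sigma_i$, and the last display accounts for its term in $Z(s)$. In the second case $\int_{-T}^sp\varphi\ge cw_i\,p(\min(s,\sigma_i))$, because $a$ varies by $o(1)$ on $[\sigma_i-\tau_i,\sigma_i]$. This proves \eqref{YZ}.

The same particle count gives
\begin{equation}\label{low}
\sum_{X_i\le R}\ell\e^{X_i-\ell}\Lambda(s)\prec\eps^2\Lambda(s)p(s)\prec\eps^2Y(s).
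\end{equation}
By Proposition \ref{smooth}(i) and (v) and Lemma \ref{test}(i), the product over the killed particles equals
\begin{equation}\label{killed}
\exp\Big(-\int_{-T}^sp(r)\Big(\varphi(r)+\sum_{j=1}^n\eps^j\Gamma_j(r,a(r))\Big)\dd r+O_\prec(\eps^nY(s))\Big).
\end{equation}
The terms with $j\ge1$ in this exponent are $\prec\eps Y(s)$. We have $|1-u|\le\e^{-u}$ for $u\le11/10$. As $\delta$ is small, it follows that
\begin{equation}\label{Mbound}
|M(s)|+|M_i(s)|\le C\e^{-Y(s)/2}.
\end{equation}
In the same way, $|\Pi|\e^{-(p,\varphi)}\le\e^{-Y(0)/2}$, which with \eqref{YZ} proves \eqref{damp}.

\emph{Step 2: optional stopping.} By Lemma \ref{test}, \eqref{low} and \eqref{Mbound}, the integrand in \eqref{mart} is $\prec\eps^{n-3}Y\e^{-Y/2}\prec\eps^{n-3}$ on $\cG$. The event $\cG$ is not adapted, so we argue as follows. Restrict to $\{|M(-T)|\le C\}$, and stop \eqref{mart} as soon as $|M|$ or the absolute value of the integral exceeds the deterministic bound just obtained. A jump multiplies $|M|$ by at most $2$, so the stopped process is a martingale bounded by a constant. No stopping occurs on $\cG$, whose complement has negligible probability. Therefore
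\[
\av{M(0)}=\av{M(-T)}+O_\prec(\eps^{n-3}).
\]
By \eqref{killed} and \eqref{Mbound}, $M(0)=\Pi\e^{-K_{\varphi,T}}+O_\prec(\eps^n)$. In $M(-T)$, we replace the factors one at a time using Lemma \ref{test}(v). The intermediate products still obey \eqref{Mbound}, so the total error is again $\prec\eps^{n-3}$. We obtain
\begin{equation}\label{almost}
\av{\Pi\e^{-K_{\varphi,T}}}=\av{\prod_i\big(1-u_*(X_i(-T)+\Delta)\big)}+O_\prec(\eps^{n-3}).
\end{equation}
For $\varphi=0$ this holds with $\Delta=0$, and the same proof works for any $T\le1$.

\emph{Step 3: integration over translations.} Let
\[
\pi_s(x):=\prod_i\big(1-u_*(X_i(s)-\log W(s)+x)\big),\qquad\Xi(s):=\int_{-R/2}^{R/2}\pi_s(x)\dd x.
\]
The process $\Xi$ is translation invariant, hence stationary. On $\cG$, Step 1 with $\varphi=0$ shows that $|\pi_s|\le C$ on $[-2R/3,2R/3]$ and that $\pi_s$ is negligible on $[R/3,2R/3]$. By Lemma \ref{test}(iv), $\pi_s-1$ is negligible on $[-2R/3,-R/3]$. So, for $|d|\le D^C$ and up to a negligible error,
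\[
\int_{-R/2}^{R/2}\pi_s(\xi+d)\dd\xi=\Xi(s)-d.
\]
Under $\E_\xi$ we have $\Pi(s)=\pi_s(\xi+d_s)$, where $d_s:=\log W(s)-\log W(-D^3)$ does not depend on $\xi$. Hence the right-hand side of \eqref{almost} equals $\av{\Pi(-T)}-\Delta+O_\prec(\eps^{n-3})$. Subtracting \eqref{almost} from its version with $\varphi=0$ gives \eqref{id1}.

For $T\le1$, the left-hand side of \eqref{id2} equals, up to $O_\prec(\eps^{n-3})$,
\[
\av{\Pi(-T)-\Pi(0)}=\E\Big[\Big(\Xi(-T)-\Xi(0)+\log\frac{W(0)}{W(-T)}\Big)\1_\cG\Big]+O_\prec(\eps^n).
\]
We may truncate $\Xi$ at $\pm CR$, which changes nothing on $\cG$. By \eqref{logW} and the Cauchy--Schwarz inequality, we may then remove $\1_\cG$ at a negligible cost. The two terms in $\Xi$ cancel by stationarity, and the last term has mean $VT$. \qed

\section{Computation of $c_0$ and $c_1$}\label{s5}

We keep the notation of Section \ref{s4}, with $n=10$, and put
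\[
f(x):=x(\log x-\alpha),\qquad c_*:=\alpha+\gamma-\log(2\pi^2).
\]
The first orders of \eqref{bc} give $g_1(t,0)=-f(\lambda)$ and $\lambda m_1=\partial_yg_1(t,0)$. In a time-independent solution, each $g_j$ with $j\ge1$ is a multiple of $\cos\pi y$, so $m_1=0$. With \eqref{Gamma}, we obtain
\begin{equation}\label{first}
\Delta=\log\lambda_\infty+O_\prec(\eps^2),\qquad\Gamma_1(s,x)=-x\,\partial_yg_0(t,1)+f(\lambda(t)).
\end{equation}
For $\varphi=0$ we have $m_0=m_1=0$, and hence $g_2=0$, $\Gamma_1=x-\alpha$ and $\Gamma_2=0$. Taking $T=\eps^2$ in \eqref{id2} therefore yields
\begin{equation}\label{Vf}
\ell V=-\av{\Pi f(p(0))}+O_\prec(\eps^2).
\end{equation}
By Lemma \ref{closure}, it remains to know $H$ up to order $\eps$ on single bumps.

\emph{Order zero.} By \eqref{hier} and \eqref{first}, $H(\varphi)=\log(1+2\pi^2\int\varphi)+O_\prec(\eps)$. By Frullani's integral, the main term is, up to a negligible error, the value that $H$ takes in the deterministic model where $p\equiv\e^\xi$ and $\Pi=\e^{-p/2\pi^2}$. This model satisfies \eqref{damp}, so Lemma \ref{closure} holds for it, with the same measure $\mu$. Consequently, the averages in Lemma \ref{closure} can be computed up to $O_\prec(\eps)$ by taking $p\equiv x$ constant and replacing $\av{\Pi\,\cdot\,}$ by integration against $\e^{-x/2\pi^2}\dd x/x$.

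\emph{Order one.} Let $\varphi=w\eta_{0,\tau}\in\Phi_1$ and $T=2D^2$. Put $\kappa:=2\pi^2w$ and $\varrho:=\kappa/(1+\kappa)$. Then $\lambda=1+\kappa\theta_\tau$, where $\theta(t-\tau)\le\theta_\tau(t)\le\theta(t)$ and $\theta$ is extended by $0$ to negative times. Thus
\[
\rho(t):=\lambda(t)/\lambda_\infty=1-\varrho\,(1-\theta_\tau(t)).
\]
Integration by parts gives
\[
\frac{\mathrm d}{\mathrm dt}\int_0^1g_0(t,y)\cos(\pi y)\dd y=-\partial_yg_0(t,1)-\lambda(t).
\]
The integral on the left is zero at $t=0$ and negligible at $t=T$. So, by \eqref{first} and up to a negligible error, $\int_{-T}^0p\,\Gamma_1(s,a)\dd s=\int_0^Tf(x\lambda(t))\dd t$ when $p\equiv x$. Moreover,
\[
\int_0^\infty f(x\lambda)\,\e^{-x\lambda_\infty/2\pi^2}\frac{\dd x}x=2\pi^2\rho\,(\log\rho-c_*).
\]
Expanding \eqref{id1} to first order, we find
\begin{equation}\label{H1}
H(w\eta_{0,\tau})=\log(1+\kappa)-2\pi^2\eps H_1(w)+O_\prec(\eps^2),
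\end{equation}
where
\[
H_1(w):=\int_0^\infty\big(\rho\log\rho+c_*(1-\rho)\big)\dd t=(c_*-1)\Theta_1^\tau\varrho+\sum_{j\ge2}\frac{\Theta_j^\tau\varrho^j}{j(j-1)}
\]
and $\Theta_j^\tau:=\int_0^\infty(1-\theta_\tau)^j\dd t\in[\Theta_j,\Theta_j+\tau]$.

\emph{Inversion.} With the polynomials of \eqref{mellin}, define the linear form
\[
\cJ[F]:=\int_0^\infty(\mathsf Q_1-\alpha\mathsf Q_0)(\log w)\sum_{l=1}^J(-1)^{l-1}\binom JlF(lw)\frac{\dd w}{w^2}.
\]
It sends $w\mapsto1-\e^{-wx}$ to $f(x)$. Recall that $\log x+\gamma=\int_0^\infty(\frac1{1+\kappa}-\e^{-\kappa x})\frac{\dd\kappa}\kappa$. For $F(w)=1-\e^{-wx}$, and with a dot denoting the derivative in $\kappa$, it follows that
\[
\frac{\cJ[F]}{2\pi^2}=\int_0^\infty\Big(\frac{\dot F(0)}{1+\kappa}-\dot F\Big)\frac{\dd\kappa}\kappa-c_*\dot F(0).
\]
The functions $\log(1+\kappa)$ and $\varrho^j$ are mixtures of such $F$, against $\e^{-x/2\pi^2}\dd x/x$ and against a linear combination of gamma laws respectively. So the formula applies to them, and gives
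\[
\cJ[\log(1+\kappa)]=-2\pi^2c_*,\qquad\cJ[\varrho]=2\pi^2(1-c_*),\qquad\cJ[\varrho^j]=-\frac{2\pi^2}{j-1}\quad(j\ge2).
\]
The series for $H_1$ converges uniformly on $\R_+$ and on a complex neighbourhood of $0$, uniformly in $\tau$. Hence $\cJ$ can be applied to it term by term.

By the proof of Lemma \ref{closure}, $\av{\Pi f(p(0))}$ is, up to $O_\prec(\eps^n)$, a fixed linear combination over $\tau=l/R$ of the quantities $\cJ[w\mapsto H(w\eta_{0,\tau})]$, with the integral restricted to $[R^{-7},\ell_0^n]$. The coefficients of this combination sum to $1$. We insert \eqref{H1}, whose error term contributes $O_\prec(\eps^2)$. Removing the restriction on $w$ changes the contribution of $\log(1+\kappa)$ by $O_\prec(\eps^n)$ and that of $H_1$ by $o(1)$, because the finite differences in $\cJ$ are $O(w^J)$ near $0$. Since $\tau\to0$, \eqref{Vf} becomes
\[
\ell V=2\pi^2c_*-4\pi^4\eps\Big((c_*-1)^2\Theta_1+\sum_{j\ge2}\frac{\Theta_j}{j(j-1)^2}\Big)+o(\eps).
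\]
This identifies $V_0$ and $V_1$ in \eqref{expV}. Finally we use \eqref{cV} and $\Theta_1=3/(4\pi^2)$. We get $c_0=c_*$, the terms containing $c_*$ cancel in $c_1$, and
\[
c_1=\frac{3\pi^2}8-\frac32-2\pi^2\sum_{j\ge2}\frac{\Theta_j}{j(j-1)^2}.
\]
This completes the proof of Theorem \ref{main}. \qed

\end{document}
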